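\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\diag}{diag}

\title{Robust self-testing of all bipartite pure states\\ with two measurements per party}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two measurements per party are the fewest with which entanglement can be self-tested, and it has been open whether they suffice for every entangled pure state of two qudits. We show that they do. For each state of Schmidt rank $d\ge2$ we give an explicit Bell inequality with two $d$-outcome measurements per party, together with an exact sum-of-squares certificate for its quantum value. The inequality has a unique optimal irreducible strategy, which uses the given state. Up to local isometries, every $\eps$-optimal strategy is $O(\sqrt\eps)$-close to it, with a constant polynomial in the inverse of the smallest Schmidt coefficient. As an application, Tsirelson's problem has a negative answer already with two measurements per party.
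\end{abstract}

\section{Introduction}

A Bell experiment returns only a table of probabilities. Sometimes this table determines the state and the measurements that produced it, apart from local changes of basis and extra degrees of freedom on which nothing acts. This phenomenon is called self-testing \cite{MY}. It allows one to certify quantum devices without a model of their inner workings; see \cite{SB} for a survey.

In the most convenient self-tests a single number has to be checked, namely the value of a Bell inequality. The maximal violation of the CHSH inequality \cite{CHSH} self-tests the maximally entangled state of two qubits, and the tilted CHSH inequalities \cite{AMP} do the same for all other entangled pure states of two qubits \cite{YN,BP}. These inequalities have two measurements per party. No smaller number is possible, because all correlations are classical when one party has a single measurement.

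In higher dimensions the picture is less complete. Coladangelo, Goh and Scarani \cite{CGS}, building on \cite{YN}, proved that every state
\begin{equation}\label{eq:state}
\psi_c=\sum_{i=1}^d c_i\,e_i\otimes e_i,\qquad c_i>0,\qquad \sum_{i=1}^d c_i^2=1,\qquad d\ge2,
\end{equation}
can be self-tested. Their test prescribes a table of probabilities, with three measurements for one party and four for the other. Coladangelo \cite{Col} turned it into a Bell inequality for the maximally entangled state, and conjectured that a related family of inequalities covers all states. With two measurements per party, the maximally entangled state is self-tested by the SATWAP inequality \cite{SATWAP}, as shown by Sarkar, Saha, Kaniewski and Augusiak \cite{SSKA}; more inequalities of this kind for $d=3$ are given in \cite{PSA}. A few particular partially entangled states are covered by \cite{CMMN}. Two measurements are also known to suffice for every $\psi_c$ if the measurements of one party are trusted \cite{SBJ}. Finding $d$-outcome Bell inequalities that are maximally violated by given partially entangled states is posed as a problem in \cite{Sar}.

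In this paper we ask whether every state \eqref{eq:state} is self-tested by a Bell inequality with two untrusted measurements per party. Since an experiment never reaches the optimum exactly, we require the test to be robust: a nearly maximal value should force the strategy to be near the ideal one.

Upper bounds on quantum values are certified by sums of Hermitian squares. Our starting point is an observation of Klep, Leijenhorst and Magron \cite{KLM}, made in their solution of CHSH mod~3. If the Gram matrix of an exact certificate is written as $T\hat ZT\tp$ with $\hat Z$ positive definite, then self-testing depends only on the relations given by the columns of $T$. The optimal strategies are read off from the quotient by these relations, as in \cite{BHK}, and the entries of $\hat Z$ play no role. In \cite{KLM} the inequality is given and the relations are computed. We use the observation in the other direction.

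Our first contribution is a set of relations that determines the strategy for any state \eqref{eq:state} and any four real bases in general position. Every positive definite $\hat Z$ then gives a sum of squares with a unique minimizer. What remains is to make this sum of squares a Bell polynomial, by cancelling all products of two different measurements of one party. This way of designing inequalities is due to Barizien, Sekatski and Bancal \cite{BSB}.

Our second contribution is to achieve the cancellation for every $d$ and every $c$. We measure in the eigenbases of a diagonal matrix and of three rank-one perturbations of it. The unwanted terms then disappear by a partial fraction identity, with a diagonal $\hat Z$. Together, the two steps give the following result.

\begin{thmA}[Theorem~\ref{thm:value} and Theorem~\ref{thm:unique}]\label{thm:A}
For every state $\psi_c$ there is an explicit Bell inequality with two $d$-outcome measurements per party that has, up to unitary equivalence, a unique optimal irreducible strategy. The state of this strategy is $\psi_c$.
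\end{thmA}

This proves that Bell inequalities of the kind sought in \cite{Col} exist, although our family is not the one proposed there. The same certificate gives robustness.

\begin{thmA}[Theorem~\ref{thm:robust}]\label{thm:B}
If a strategy comes within $\eps$ of the maximal quantum value of this inequality, then up to local isometries and an auxiliary state it is $O(\sqrt\eps)$-close to the optimal irreducible strategy. The implied constant, and the coefficients of the inequality, are bounded by a polynomial in $1/\min_ic_i$.
\end{thmA}

Our third contribution is an application. The outcomes of a self-test can serve as the questions of a second Bell test, an idea known as introspection \cite{NW}. With our inequality this reduces every bipartite Bell scenario to one with two measurements per party. The correlation sets in the next statement are defined in Section~\ref{sec:corr}.

\begin{thmA}[Theorem~\ref{thm:reduction} and Corollary~\ref{cor:sep}]\label{thm:C}
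Each quantum correlation set with $d$ measurements and $n$ outcomes is a linear image of a face of the corresponding set with two measurements and $dn$ outcomes. In particular, the finite-dimensional, tensor-product, approximate and commuting models are pairwise distinct with two measurements per party.
\end{thmA}

The paper is organized as follows. After the preliminaries we define the reference strategy and the Bell inequality, and give the certificate. We then extract the optimizer, prove robustness, and derive the reduction. The Methods section contains the linear algebra behind the construction. The proofs of Theorems~\ref{thm:robust} and~\ref{thm:reduction} are completed in the appendices.

\section{Results}

\subsection{Preliminaries}

\subsubsection{Strategies and sums of squares}

Throughout, $x,y\in\{0,1\}$ label measurements and $i,j,k,l\in\{1,\dots,d\}$ label outcomes. We work with polynomials in Hermitian noncommuting variables $A^x_i$ and $B^y_j$. Let $\cI$ be the two-sided ideal given by the relations
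\[
A^x_iA^x_j=\delta_{ij}A^x_i,\quad \sum_iA^x_i=1,\quad
B^y_iB^y_j=\delta_{ij}B^y_i,\quad \sum_jB^y_j=1,\quad
A^x_iB^y_j=B^y_jA^x_i .
\]
A \emph{strategy} consists of a Hilbert space $\cH$, a unit vector $\psi\in\cH$, and Hermitian operators on $\cH$ satisfying these relations. We use the same symbol for a polynomial and for its value on a strategy. A strategy is \emph{irreducible} if its operators have no common closed invariant subspace other than $0$ and $\cH$. It is a \emph{tensor-product strategy} if $\cH=\cH_A\otimes\cH_B$, with the $A^x_i$ acting on the first factor and the $B^y_j$ on the second. No bound on the dimension is assumed.

A \emph{Bell polynomial} is a real linear combination $p$ of the products $A^x_iB^y_j$. The value of a strategy is $\ip{\psi}{p\psi}$. We write $\beta_q$ for the supremum over all strategies, and $\beta_{\mathrm{cl}}$ for the maximum over deterministic strategies, in which every variable is $0$ or $1$. Suppose that
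\[
\beta-p=\sum_m z_m\,g_m^*g_m \mod\cI,\qquad z_m>0 .
\]
Then $\beta_q\le\beta$, and a strategy of value at least $\beta-\eps$ satisfies
\begin{equation}\label{eq:small}
\|g_m\psi\|^2\le\eps/z_m\qquad\text{for all }m .
\end{equation}

\subsubsection{Correlation sets}\label{sec:corr}

Strategies with $m$ measurements per party and $n$ outcomes per measurement are defined in the same way. The correlation of a strategy is the table $P(r,s|\alpha,\beta)=\ip{\psi}{A^\alpha_rB^\beta_s\psi}$. We denote by $\cC_{qc}(m,n)$ the set of correlations of all strategies, by $\cC_{qs}(m,n)$ that of tensor-product strategies, and by $\cC_q(m,n)$ that of finite-dimensional tensor-product strategies. The closure of $\cC_q(m,n)$ is $\cC_{qa}(m,n)$. We have
\[
\cC_q(m,n)\subseteq\cC_{qs}(m,n)\subseteq\cC_{qa}(m,n)\subseteq\cC_{qc}(m,n),
\]
and Tsirelson's problem asks whether the last inclusion is an equality. These sets do not change if positive operator-valued measurements are allowed. This follows from Naimark dilation; see \cite[Section~3]{Fri} for the commuting model. We measure tables in the norm
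\[
\|P\|=\max_{\alpha,\beta}\sum_{r,s}|P(r,s|\alpha,\beta)| .
\]

\subsection{The reference strategy}

By the Schmidt decomposition, every entangled pure state of two finite-dimensional systems has the form \eqref{eq:state} up to local isometries. Fix $c=(c_1,\dots,c_d)$, and put
\[
\Lambda=\diag(c_1,\dots,c_d),\qquad D=\diag(1,2,\dots,d),\qquad u=(1,\dots,1)\tp,\qquad f=\Lambda^{-1}u,
\]
\[
S=\|f\|^2=\sum_ic_i^{-2},\qquad \sigma=\frac1{10S}.
\]
Note that $4\le d^2\le S\le(\min_ic_i)^{-4}$. Consider the real symmetric matrices
\begin{equation}\label{eq:matrices}
M_0=D,\qquad M_1=D+ff\tp,\qquad N_0=D+\sigma uu\tp,\qquad N_1=D-\sigma uu\tp .
\end{equation}
Choose orthonormal bases $(a^x_i)_i$ and $(b^y_j)_j$ of $\R^d$ with
\[
M_xa^x_i=\lambda^x_ia^x_i,\qquad N_yb^y_j=\mu^y_jb^y_j,\qquad a^0_i=e_i .
\]
The \emph{reference strategy} has the state $\psi_c\in\C^d\otimes\C^d$ and the measurements
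\[
\hat A^x_i=a^x_i(a^x_i)\tp\otimes I,\qquad \hat B^y_j=I\otimes b^y_j(b^y_j)\tp .
\]
We write $\hat X$ for the value of a polynomial $X$ on the reference strategy. Its amplitudes are
\[
\zeta^{xy}_{ij}=\ip{a^x_i\otimes b^y_j}{\psi_c}=\ip{b^y_j}{\Lambda a^x_i}.
\]

We need two properties of these bases, both proved in Section~\ref{sec:methods}. The first says that they are in general position.

\begin{lemma}\label{lem:overlap}
Each of the numbers
\[
\ip{a^0_i}{a^1_j},\qquad \ip{b^0_i}{b^1_j},\qquad \zeta^{xy}_{ij},\qquad \mu^0_i-\mu^1_j,\qquad \mu^y_j-\lambda^x_i
\]
has absolute value at least $1/(40S^3)$.
\end{lemma}

We can therefore define nonzero real numbers and polynomials by
\begin{equation}\label{eq:relations}
w^x_{ijk}=\ip{b^0_j}{b^1_k}\,\frac{\zeta^{x1}_{ik}}{\zeta^{x0}_{ij}},\qquad
g^x_{ijk}=A^x_iB^0_j\bigl(B^1_k-w^x_{ijk}\bigr).
\end{equation}
In physical terms, $w^x_{ijk}$ is the weak value \cite{AAV} of $\hat B^1_k$ between $\psi_c$ and $a^x_i\otimes b^0_j$. Since
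\[
\hat A^x_i\hat B^0_j\hat B^1_k\psi_c=\ip{b^0_j}{b^1_k}\,\zeta^{x1}_{ik}\;a^x_i\otimes b^0_j,\qquad
\hat A^x_i\hat B^0_j\psi_c=\zeta^{x0}_{ij}\;a^x_i\otimes b^0_j,
\]
we have
\begin{equation}\label{eq:vanish}
\hat g^x_{ijk}\psi_c=0 .
\end{equation}

The second property is the reason for the choice \eqref{eq:matrices}.

\begin{lemma}\label{lem:split}
There are numbers $z^x_{ik}\in[1,60S]$, given by \eqref{eq:z} below, such that for all $j$,
\begin{equation}\label{eq:split}
z^x_{ik}\,w^x_{ijk}=-(-1)^x\left(\frac1{\mu^0_j-\mu^1_k}+\frac1{\mu^1_k-\lambda^x_i}\right).
\end{equation}
\end{lemma}

The first term in parentheses does not depend on $x$ or $i$, and the second does not depend on $j$. The sign in front is opposite for the two values of $x$.

\subsection{The Bell inequality and its quantum value}

Define the Bell polynomial
\begin{equation}\label{eq:bell}
p_c=-\sum_{x,y}\sum_{i,j}h^{xy}_{ij}\,A^x_iB^y_j,
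\end{equation}
where
\[
h^{x0}_{ij}=\sum_kz^x_{ik}\,(w^x_{ijk})^2,\qquad
h^{x1}_{ik}=z^x_{ik}+\frac{2(-1)^x}{\mu^1_k-\lambda^x_i}.
\]
By Lemmas~\ref{lem:overlap} and~\ref{lem:split}, these coefficients are bounded by a fixed power of $S$.

\begin{theorem}\label{thm:value}
We have
\begin{equation}\label{eq:sos}
-p_c=\sum_x\sum_{i,j,k}z^x_{ik}\,(g^x_{ijk})^*g^x_{ijk}\mod\cI .
\end{equation}
Consequently $\beta_{\mathrm{cl}}<\beta_q=0$, and the reference strategy is optimal.
\end{theorem}

\begin{proof}
We compute modulo $\cI$. Expanding one square gives
\[
(g^x_{ijk})^*g^x_{ijk}=A^x_i\Bigl(B^1_kB^0_jB^1_k+(w^x_{ijk})^2B^0_j-w^x_{ijk}\bigl(B^0_jB^1_k+B^1_kB^0_j\bigr)\Bigr).
\]
Fix $x$ and $i$, multiply by $z^x_{ik}$, and sum over $j$ and $k$. Because $z^x_{ik}$ does not depend on $j$ and $\sum_jB^0_j=1$, the first term in parentheses contributes $\sum_kz^x_{ik}B^1_k$. The second contributes $\sum_jh^{x0}_{ij}B^0_j$. By \eqref{eq:split}, the third contributes
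\[
(-1)^x\,\Gamma+(-1)^x\sum_k\frac{2B^1_k}{\mu^1_k-\lambda^x_i},\qquad\text{where}\quad
\Gamma=\sum_{j,k}\frac{B^0_jB^1_k+B^1_kB^0_j}{\mu^0_j-\mu^1_k}.
\]
The polynomial $\Gamma$ is the same for all $x$ and $i$. Hence the right-hand side of \eqref{eq:sos} equals
\[
-p_c+\Bigl(\sum_iA^0_i-\sum_iA^1_i\Bigr)\Gamma=-p_c .
\]

All weights in \eqref{eq:sos} are positive, so $\beta_q\le0$. The reference strategy has value $0$ by \eqref{eq:vanish}. In a deterministic strategy, choose $i,j,k$ with $A^0_i=B^0_j=1$ and $B^1_k=0$, which is possible because $d\ge2$. Then $g^0_{ijk}=-w^0_{ijk}\ne0$, so the value is negative.
\end{proof}

\subsection{Optimizer extraction}

Following \cite{KLM}, we now set the weights aside and use only the relations $g^x_{ijk}$. We show that, modulo these relations, the $d^2$ vectors $A^0_iB^0_j\psi$ span a copy of the reference strategy. We keep track of errors from the start.

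From here on, $O(\sqrt\eps)$ denotes a number, vector or operator of norm at most $S^C\sqrt\eps$, where $C$ is an absolute constant. We write $X\approx Y$ if $X-Y=O(\sqrt\eps)$. This relation is preserved by sums over a bounded number of outcome indices, and by division by any number in Lemma~\ref{lem:overlap}.

We will use the polynomials
\begin{equation}\label{eq:units}
E_i=\frac{A^0_1A^1_1A^0_i}{\ip{a^0_1}{a^1_1}\ip{a^1_1}{a^0_i}},\qquad
F_j=\frac{B^0_1B^1_1B^0_j}{\ip{b^0_1}{b^1_1}\ip{b^1_1}{b^0_j}} .
\end{equation}
On the reference strategy they are matrix units:
\[
\hat E_i=a^0_1(a^0_i)\tp\otimes I,\qquad \hat F_j=I\otimes b^0_1(b^0_j)\tp .
\]
In particular, the reference strategy is irreducible.

\begin{lemma}\label{lem:L}
Suppose a strategy has value at least $-\eps$ for $p_c$. Define a linear map $L:\C^d\otimes\C^d\to\cH$ by
\[
L(a^0_i\otimes b^0_j)=\xi_{ij},\qquad \xi_{ij}=A^0_iB^0_j\psi/\zeta^{00}_{ij}.
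\]
Then $L\psi_c=\psi$, the vectors $\xi_{ij}$ are orthogonal with $\|\xi_{ij}\|^2\approx1$, and
\begin{equation}\label{eq:intertwine}
XL\approx L\hat X\qquad\text{for each of the variables }X=A^x_i,\ B^y_j .
\end{equation}
\end{lemma}

\begin{proof}
For each pair $(x,y)$ define a linear map $L_{xy}$ by
\[
L_{xy}(a^x_i\otimes b^y_j)=A^x_iB^y_j\psi/\zeta^{xy}_{ij},
\]
so that $L=L_{00}$. Directly from the definition,
\begin{equation}\label{eq:exact}
L_{xy}\psi_c=\psi,\qquad A^x_iL_{xy}=L_{xy}\hat A^x_i,\qquad B^y_jL_{xy}=L_{xy}\hat B^y_j .
\end{equation}
For \eqref{eq:intertwine} it is therefore enough to show that the four maps agree up to $O(\sqrt\eps)$.

By \eqref{eq:small} and \eqref{eq:sos} we have $\|g^x_{ijk}\psi\|\le\sqrt\eps$. Expanding $b^1_k$ in the basis $(b^0_j)_j$ and using \eqref{eq:relations}, we get
\[
(L_{x1}-L_{x0})(a^x_i\otimes b^1_k)
=\frac1{\zeta^{x1}_{ik}}\Bigl(A^x_iB^1_k\psi-\sum_jw^x_{ijk}A^x_iB^0_j\psi\Bigr)
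=\frac1{\zeta^{x1}_{ik}}\sum_jg^x_{ijk}\psi .
\]
Thus $L_{x1}\approx L_{x0}$. By \eqref{eq:exact}, it follows that $B^y_jL_{x0}\approx L_{x0}\hat B^y_j$ for both values of $y$.

Apply this three times to the word $Y=B^0_jB^1_1B^0_l$. For both values of $x$ we obtain $L_{x0}\hat Y\psi_c\approx YL_{x0}\psi_c=Y\psi$, and so $(L_{00}-L_{10})\hat Y\psi_c\approx0$. On the other hand,
\[
\hat Y\psi_c=\ip{b^0_j}{b^1_1}\ip{b^1_1}{b^0_l}\;(\Lambda\otimes I)(b^0_l\otimes b^0_j).
\]
As $j$ and $l$ are arbitrary, $(L_{00}-L_{10})(\Lambda\otimes I)\approx0$. Since $\|\Lambda^{-1}\|\le\sqrt S$, we conclude that $L_{00}\approx L_{10}$. This proves \eqref{eq:intertwine}.

The vectors $\xi_{ij}$ lie in the ranges of mutually orthogonal projections, and $\|\xi_{ij}\|\le40S^3$. By \eqref{eq:intertwine} we have $E_iF_j\xi_{ij}\approx\xi_{11}$ and $(E_iF_j)^*\xi_{11}\approx\xi_{ij}$. Hence
\[
\|\xi_{ij}\|^2\approx\ip{(E_iF_j)^*\xi_{11}}{\xi_{ij}}=\ip{\xi_{11}}{E_iF_j\xi_{ij}}\approx\|\xi_{11}\|^2 .
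\]
Finally, $\sum_{i,j}(\zeta^{00}_{ij})^2\|\xi_{ij}\|^2=\|\psi\|^2=1$ and $\sum_{i,j}(\zeta^{00}_{ij})^2=1$, so $\|\xi_{ij}\|^2\approx1$.
\end{proof}

\begin{theorem}\label{thm:unique}
Every optimal strategy for $p_c$, restricted to the invariant subspace generated by its state, is unitarily equivalent to the reference strategy. In particular, the reference strategy is the only optimal irreducible strategy up to unitary equivalence.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:L} with $\eps=0$. Then $L$ is an isometry with $L\psi_c=\psi$ and $XL=L\hat X$ for every polynomial $X$. The vectors $\hat X\psi_c$ fill $\C^d\otimes\C^d$, because the reference strategy is irreducible. Hence the range of $L$ is the space of all vectors $X\psi$. For an irreducible strategy this space is $\cH$.
\end{proof}

\subsection{Robust self-testing with two measurements per party}

In \cite{KLM}, the local isometries come from the stability of representations of a finite group. Our measurements need not generate a finite group, so we build the isometries from the polynomials \eqref{eq:units}. The next lemma normalizes them.

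\begin{lemma}\label{lem:K}
In the setting of Lemma~\ref{lem:L}, the $C^*$-algebra generated by the operators $A^x_i$ contains elements $K_0,K_1,\dots,K_d$ with $\sum_{i=0}^dK_i^*K_i=I$ and
\[
K_0L\approx0,\qquad K_iL\approx L\hat E_i,\qquad K_i^*L\approx L\hat E_i^*\qquad(1\le i\le d).
\]
The $C^*$-algebra generated by the operators $B^y_j$ contains elements $K'_0,\dots,K'_d$ with the same properties for $\hat F_1,\dots,\hat F_d$.
\end{lemma}

\begin{proof}
Let $R=\sum_iE_i^*E_i$, which is positive semidefinite, and set
\[
K_0=(I+R)^{-1}(I-R),\qquad K_i=2E_i(I+R)^{-1}=E_i(I+K_0).
\]
The identity $(I-R)^2+4R=(I+R)^2$ gives $\sum_{i=0}^dK_i^*K_i=I$. Since $\hat R=I$, equation \eqref{eq:intertwine} gives $(I-R)L\approx0$. As $\|(I+R)^{-1}\|\le1$, also $K_0L\approx0$. Therefore
\[
K_iL\approx E_iL\approx L\hat E_i,\qquad
K_i^*L=(I+K_0)E_i^*L\approx(I+K_0)L\hat E_i^*\approx L\hat E_i^* .
\]
The proof for the second party is identical.
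\end{proof}

\begin{theorem}\label{thm:robust}
There is an absolute constant $C$ with the following property. Suppose a tensor-product strategy on $\cH_A\otimes\cH_B$ has value at least $-\eps$ for $p_c$. Then there are Hilbert spaces $\cK_A,\cK_B$, isometries $U_A:\cH_A\to\C^d\otimes\cK_A$ and $U_B:\cH_B\to\C^d\otimes\cK_B$, and a unit vector $\phi\in\cK_A\otimes\cK_B$ such that
\begin{equation}\label{eq:robust}
\bigl\|(U_A\otimes U_B)X\psi-(\hat X\psi_c)\otimes\phi\bigr\|\le S^C\sqrt\eps
\end{equation}
for every $X$ among $1$, $A^x_i$, $B^y_j$ and $A^x_iB^y_j$.
\end{theorem}

The full proof is in Appendix~\ref{app:robust}.

\begin{proof}[Sketch of the proof]
The isometry $U_A$ applies $K_i$ and records the basis vector $a^0_i$, and $U_B$ is defined in the same way. By Lemma~\ref{lem:K}, $(U_A\otimes U_B)Lv$ is close to $v\otimes\xi_{11}$ for every unit vector $v$. By Lemma~\ref{lem:L}, $X\psi$ is close to $L\hat X\psi_c$.
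\end{proof}

\subsection{Reduction of arbitrary Bell scenarios}

Fix $d\ge2$ and take $c_i=1/\sqrt d$, so that $S=d^2$. Consider the scenario with two measurements per party whose outcomes are pairs $(i,r)\in\{1,\dots,d\}\times\{1,\dots,n\}$. For a table $P$ in this scenario define
\[
p(P)=-\sum_{x,y}\sum_{i,j,r,s}h^{xy}_{ij}\,P\bigl((i,r),(j,s)\,|\,x,y\bigr),\qquad
(\Pi P)(r,s|i,j)=\frac{P\bigl((i,r),(j,s)\,|\,0,0\bigr)}{(\zeta^{00}_{ij})^2}.
\]
The functional $p$ applies our inequality to the first components of the outcomes, so $p\le0$ on $\cC_{qc}(2,dn)$. The linear map $\Pi$ reads the first components as questions and the second components as answers.

\begin{theorem}\label{thm:reduction}
For every model $t\in\{q,qs,qa,qc\}$,
\[
\Pi\bigl(\{P\in\cC_t(2,dn):p(P)=0\}\bigr)=\cC_t(d,n).
\]
Moreover, if $P\in\cC_t(2,dn)$ and $p(P)\ge-\eps$, then there is $Q\in\cC_t(d,n)$ with $\|\Pi P-Q\|\le d^{C}\sqrt\eps$, where $C$ is an absolute constant.
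\end{theorem}

The full proof is in Appendix~\ref{app:reduction}.

\begin{proof}[Sketch of the proof]
To realize a given correlation, the parties run the reference strategy and use its outcomes as their questions. Conversely, $(\Pi P)(\cdot,\cdot|i,j)$ is obtained by measuring the vector $\xi_{ij}$. By Lemma~\ref{lem:K}, the parties can prepare this vector from $\xi_{11}$ by local operations, of which the first depends only on $i$ and the second only on $j$.
\end{proof}

Natarajan and Zhang \cite{NZ} showed that the undecidability of quantum values \cite{JNVWY} persists for games with a bounded number of questions. The second part of the next corollary lowers this number to two, for Bell functionals.

\begin{corollary}\label{cor:sep}
\begin{enumerate}
\item[(i)] For some $n$,
\[
\cC_q(2,n)\subsetneq\cC_{qs}(2,n)\subsetneq\cC_{qa}(2,n)\subsetneq\cC_{qc}(2,n).
\]
\item[(ii)] There is a constant $\eps_0>0$ such that no algorithm, given $n$ and a linear functional with rational coefficients in $[-1,1]$, approximates its supremum over $\cC_q(2,n)$ within $\eps_0$.
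\end{enumerate}
\end{corollary}

\begin{proof}
(i) The three inclusions are strict in suitable finite scenarios, by \cite{CS}, \cite{Slo} and \cite{JNVWY} respectively. Adding unused measurements and outcomes preserves strictness, so all three are strict in a single scenario $(d,n')$. By Theorem~\ref{thm:reduction}, two models that agree in the scenario $(2,dn')$ also agree in $(d,n')$.

(ii) By \cite{NZ}, there are constants $d$ and $\gamma>0$ such that no algorithm approximates within $\gamma$ the quantum value of a given game with $d$ questions per player. Let $G$ be the winning probability of such a game, viewed as a linear functional, and let $\omega$ be its supremum over $\cC_q(d,n)$. Note that $|G(P)|\le\|P\|$. For $\tau>0$, Theorem~\ref{thm:reduction} shows that the supremum of $G\circ\Pi+\tau p$ over $\cC_q(2,dn)$ is at least $\omega$ and at most
\[
\omega+\sup_{\eps\ge0}\bigl(d^C\sqrt\eps-\tau\eps\bigr)=\omega+\frac{d^{2C}}{4\tau}.
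\]
Fix an integer $\tau\ge d^{2C}/\gamma$, so that this supremum is within $\gamma/4$ of $\omega$. The coefficients of $G\circ\Pi+\tau p$ are computable, and they are bounded by an integer $W$ that depends only on $d$ and $\gamma$. Divide them by $W$ and round them to rationals in $[-1,1]$ with error at most $\gamma/(16W)$. Rounding changes the supremum by at most $\gamma/(4W)$. An approximation within $\eps_0=\gamma/(2W)$ would therefore give $\omega$ within $\gamma$.
\end{proof}

\section{Discussion}

We have shown that the smallest possible number of measurements suffices to self-test every entangled pure state of two qudits. The test is a single Bell inequality, its certificate is an identity that can be checked by hand, and its robustness is polynomial. The optimal irreducible strategy is unique also among commuting strategies of infinite dimension.

Several questions remain. We chose the matrices \eqref{eq:matrices} to keep the estimates short, and made no attempt to optimize the constants or the gap between the classical and quantum values. An experiment would call for a better choice of $D$, $u$ and $\sigma$. We also do not know how many outcomes are needed. Maximally entangled states of unbounded dimension have self-tests of constant size \cite{MPS}, whereas we use $d$ outcomes for a general state. Likewise, Corollary~\ref{cor:sep} does not identify the least $n$ with $\cC_{qa}(2,n)\ne\cC_{qc}(2,n)$. Finally, relations of the form \eqref{eq:relations} make sense for any number of parties, and one may ask for which multipartite states they can be combined into a Bell polynomial.

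\section{Methods}\label{sec:methods}

In this section we prove Lemmas~\ref{lem:overlap} and~\ref{lem:split}. Both rest on the classical fact that the eigenbases of two symmetric matrices differing by rank one are related by a rescaled Cauchy matrix; see, e.g., \cite{Gol}. We derive the formulas that we need.

\subsection{Rank-one perturbations}

\begin{lemma}\label{lem:rankone}
Let $\tau\in\R$, and let $v\in\R^d$ satisfy $|v_l|\ge1$ for all $l$. Then every unit eigenvector $a$ of $D+\tau vv\tp$ satisfies
\[
|\ip va|\ge\frac1{1+4|\tau|\,\|v\|^2}.
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be the eigenvalue and put $\eta=|\ip va|$. The eigenvalue equation reads $(l-\lambda)a_l=-\tau\ip va\,v_l$. Let $i\in\{1,\dots,d\}$ be closest to $\lambda$. Then $|l-\lambda|\ge1/2$ for $l\ne i$, so $a'=a-a_ie_i$ satisfies $\|a'\|\le2|\tau|\eta\|v\|$. Moreover,
\[
|a_i|\le|v_ia_i|\le\eta+\|v\|\,\|a'\| .
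\]
Since $\|v\|\ge1$, we get
\[
1\le|a_i|+\|a'\|\le\eta+2\|v\|\,\|a'\|\le\eta\bigl(1+4|\tau|\,\|v\|^2\bigr).\qedhere
\]
\end{proof}

Applied to the matrices \eqref{eq:matrices}, the lemma gives
\begin{equation}\label{eq:lower}
|\ip f{a^0_i}|\ge1,\qquad |\ip f{a^1_i}|\ge\frac1{1+4S}\ge2\sigma,\qquad |\ip u{b^y_j}|\ge\frac1{1+4\sigma d}\ge\frac12 .
\end{equation}

\subsection{Overlaps and amplitudes}

Pairing the identities $M_1-M_0=ff\tp$ and $N_0-N_1=2\sigma uu\tp$ with eigenvectors on both sides gives
\begin{align}
(\lambda^1_j-\lambda^0_i)\,\ip{a^0_i}{a^1_j}&=\ip f{a^0_i}\ip f{a^1_j},\label{eq:cauchyA}\\
(\mu^0_j-\mu^1_k)\,\ip{b^0_j}{b^1_k}&=2\sigma\ip u{b^0_j}\ip u{b^1_k}.\label{eq:cauchyB}
\end{align}

The amplitudes have the same form. The eigenvalue equation for $M_x=D+xff\tp$ is $(D-\lambda^x_i)a^x_i=-x\ip f{a^x_i}f$. Multiply it by $\Lambda$, which commutes with $D$ and sends $f$ to $u$. Using $\ip u{\Lambda a^x_i}=\ip c{a^x_i}$, we find
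\[
(N_y-\lambda^x_i)\,\Lambda a^x_i=t^{xy}_i\,u,\qquad\text{where}\quad
t^{xy}_i=(-1)^y\sigma\ip c{a^x_i}-x\ip f{a^x_i}.
\]
Pairing with $b^y_j$ gives
\begin{equation}\label{eq:cauchyAB}
(\mu^y_j-\lambda^x_i)\,\zeta^{xy}_{ij}=t^{xy}_i\,\ip u{b^y_j}.
\end{equation}

For $x=0$ we have $t^{0y}_i=(-1)^y\sigma c_i$, and $c_i\ge S^{-1/2}$. For $x=1$ we have $|\sigma\ip c{a^1_i}|\le\sigma\le\frac12|\ip f{a^1_i}|$ by \eqref{eq:lower}. Hence
\begin{equation}\label{eq:t}
|t^{xy}_i|\ge\sigma S^{-1/2},\qquad \frac{t^{00}_i}{t^{01}_i}=-1,\qquad \frac13\le\frac{t^{10}_i}{t^{11}_i}\le3 .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:overlap}]
By \eqref{eq:lower} and \eqref{eq:t}, the right-hand sides of \eqref{eq:cauchyA}, \eqref{eq:cauchyB} and \eqref{eq:cauchyAB} have absolute value at least $\frac12\sigma S^{-1/2}=1/(20S^{3/2})$. Each left-hand side is a difference of eigenvalues times a number of absolute value at most $1$. All eigenvalues of the matrices \eqref{eq:matrices} lie in $[0,2S]$. Both factors therefore have absolute value at least $1/(40S^{5/2})$.
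\end{proof}

\subsection{The weights of the certificate}

Define
\begin{equation}\label{eq:z}
z^x_{ik}=\frac1{2\sigma\ip u{b^1_k}^2}\left|\frac{t^{x0}_i}{t^{x1}_i}\right| .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
We have $\frac14\le\ip u{b^1_k}^2\le d$. Together with \eqref{eq:t}, this gives
\[
1\le\frac1{6\sigma d}\le z^x_{ik}\le\frac6\sigma=60S .
\]
Now substitute \eqref{eq:cauchyB} and \eqref{eq:cauchyAB} into the definition of $w^x_{ijk}$. The factor $\ip u{b^0_j}$ cancels, and
\begin{align*}
w^x_{ijk}&=2\sigma\ip u{b^1_k}^2\;\frac{t^{x1}_i}{t^{x0}_i}\cdot\frac{\mu^0_j-\lambda^x_i}{(\mu^0_j-\mu^1_k)(\mu^1_k-\lambda^x_i)}\\
&=2\sigma\ip u{b^1_k}^2\;\frac{t^{x1}_i}{t^{x0}_i}\left(\frac1{\mu^0_j-\mu^1_k}+\frac1{\mu^1_k-\lambda^x_i}\right).
\end{align*}
By \eqref{eq:t}, the sign of $t^{x1}_i/t^{x0}_i$ is $-(-1)^x$. Multiplying by $z^x_{ik}$ gives \eqref{eq:split}.
\end{proof}

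\section*{Data and code availability}
No data or code was used. None of the proofs relies on a computer calculation.

\appendix

\section{Proof of Theorem~\ref{thm:robust}}\label{app:robust}

\begin{proof}
Let $L$, $K_i$ and $K'_j$ be as in Lemmas~\ref{lem:L} and~\ref{lem:K}. The operators $K_i$ act on $\cH_A$, the operators $K'_j$ act on $\cH_B$, and all of them are contractions. Put $\cK_A=\cH_A\oplus\cH_A$ and $\cK_B=\cH_B\oplus\cH_B$, and define
\begin{align*}
U_A\eta&=\sum_{i=1}^da^0_i\otimes(K_i\eta\oplus0)+a^0_1\otimes(0\oplus K_0\eta),\\
U_B\eta&=\sum_{j=1}^db^0_j\otimes(K'_j\eta\oplus0)+b^0_1\otimes(0\oplus K'_0\eta).
\end{align*}
In each line the summands are orthogonal. Hence $\|U_A\eta\|^2=\sum_{i=0}^d\|K_i\eta\|^2=\|\eta\|^2$, and likewise for $U_B$. Write $U=U_A\otimes U_B$. We identify $\cH_A\otimes\cH_B$ with the tensor product of the first summands of $\cK_A$ and $\cK_B$, and write the two factors $\C^d$ first.

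Let $v\in\C^d\otimes\C^d$ have norm at most $1$. The components of $ULv$ are the vectors $K_iK'_jLv$ with $0\le i,j\le d$. If $i=0$ or $j=0$, this vector is $O(\sqrt\eps)$, because $K_i$ and $K'_j$ are commuting contractions and $K_0L\approx0\approx K'_0L$. If $i,j\ge1$, then
\[
K_iK'_jLv\approx L\hat E_i\hat F_jv=\ip{a^0_i\otimes b^0_j}{v}\,\xi_{11},
\]
where the inner product is linear in its second argument. Summing over $i$ and $j$ gives
\[
ULv\approx v\otimes\xi_{11}.
\]

Choose a unit vector $\phi$ with $\xi_{11}=\|\xi_{11}\|\phi$. By Lemma~\ref{lem:L}, $\phi\approx\xi_{11}$. If $X$ is a product of at most two variables, the same lemma gives $X\psi=XL\psi_c\approx L\hat X\psi_c$. Taking $v=\hat X\psi_c$, we conclude that
\[
UX\psi\approx UL\hat X\psi_c\approx(\hat X\psi_c)\otimes\phi .
\]
This is \eqref{eq:robust}.
\end{proof}

\section{Proof of Theorem~\ref{thm:reduction}}\label{app:reduction}

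\begin{proof}
We first show that every $Q\in\cC_t(d,n)$ is the image of a point of the face. Define
\[
P\bigl((i,r),(j,s)\,|\,x,y\bigr)=(\zeta^{xy}_{ij})^2\,Q(r,s|i,j).
\]
Then $\Pi P=Q$, and $p(P)=0$ because the reference strategy has value $0$. If $Q$ is realized by measurements $X^i_r$, $Y^j_s$ and a state $\phi$, then $P$ is realized by the measurements $\hat A^x_i\otimes X^i_r$, $\hat B^y_j\otimes Y^j_s$ and the state $\psi_c\otimes\phi$. So $P\in\cC_t(2,dn)$ for $t\in\{q,qs,qc\}$. The case $t=qa$ follows because $Q\mapsto P$ is continuous.

It remains to prove the last assertion of the theorem, whose case $\eps=0$ is the reverse inclusion. Let $t\in\{q,qs,qc\}$, and let $P$ be realized in this model by projective measurements $A^x_{(i,r)}$, $B^y_{(j,s)}$ and a state $\psi$. The operators
\[
A^x_i=\sum_rA^x_{(i,r)},\qquad B^y_j=\sum_sB^y_{(j,s)}
\]
form a strategy of value at least $-\eps$ for $p_c$, so Lemmas~\ref{lem:L} and~\ref{lem:K} apply. By the definition of $\xi_{ij}$,
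\begin{equation}\label{eq:PiP}
(\Pi P)(r,s|i,j)=\|A^0_{(i,r)}B^0_{(j,s)}\xi_{ij}\|^2,\qquad
\sum_{r,s}(\Pi P)(r,s|i,j)=\|\xi_{ij}\|^2\approx1 .
\end{equation}

Choose a unit vector $\phi$ with $\xi_{11}=\|\xi_{11}\|\phi$, and put $\eta_{ij}=K_i^*(K'_j)^*\phi$. By Lemma~\ref{lem:K},
\[
\eta_{ij}\approx L\hat E_i^*\hat F_j^*(a^0_1\otimes b^0_1)=\xi_{ij}.
\]
Define positive semidefinite operators
\[
X^i_r=K_iA^0_{(i,r)}K_i^*,\qquad Y^j_s=K'_jB^0_{(j,s)}(K'_j)^* .
\]
They lie in the algebras of the first and second party respectively, and $\sum_rX^i_r\preceq I$ and $\sum_sY^j_s\preceq I$. Set
\[
Q_0(r,s|i,j)=\ip\phi{X^i_rY^j_s\phi}=\|A^0_{(i,r)}B^0_{(j,s)}\eta_{ij}\|^2 .
\]
For fixed $i$ and $j$, the projections $A^0_{(i,r)}B^0_{(j,s)}$ are mutually orthogonal. The Cauchy--Schwarz inequality therefore gives
\[
\sum_{r,s}\bigl|(\Pi P-Q_0)(r,s|i,j)\bigr|\le\|\xi_{ij}-\eta_{ij}\|\,\bigl(\|\xi_{ij}\|+\|\eta_{ij}\|\bigr)=O(\sqrt\eps),
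\]
with a constant that does not depend on $n$.

Now add $I-\sum_rX^i_r$ to $X^i_1$, and add $I-\sum_sY^j_s$ to $Y^j_1$. This gives positive operator-valued measurements, whose correlation $Q$ in the state $\phi$ lies in $\cC_t(d,n)$. We have $Q\ge Q_0$ entrywise. For each $(i,j)$, the entries of $Q$ sum to $1$, and those of $Q_0$ sum to $1+O(\sqrt\eps)$ by \eqref{eq:PiP} and the last estimate. Hence $\|Q-Q_0\|=O(\sqrt\eps)$, and so $\|\Pi P-Q\|=O(\sqrt\eps)$. Since $S=d^2$, this is the stated bound.

Finally, let $t=qa$. Write $P$ as a limit of correlations $P_m\in\cC_q(2,dn)$, and choose $Q_m\in\cC_q(d,n)$ with $\|\Pi P_m-Q_m\|\le d^C\sqrt{-p(P_m)}$. Any limit point of the bounded sequence $(Q_m)$ lies in $\cC_{qa}(d,n)$ and satisfies the bound.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMP} A.~Ac\'in, S.~Massar and S.~Pironio. Randomness versus nonlocality and entanglement. \emph{Phys. Rev. Lett.} 108, 100402 (2012).

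\bibitem{AAV} Y.~Aharonov, D.~Z. Albert and L.~Vaidman. How the result of a measurement of a component of the spin of a spin-1/2 particle can turn out to be 100. \emph{Phys. Rev. Lett.} 60, 1351 (1988).

\bibitem{BP} C.~Bamps and S.~Pironio. Sum-of-squares decompositions for a family of Clauser--Horne--Shimony--Holt-like inequalities and their application to self-testing. \emph{Phys. Rev. A} 91, 052111 (2015).

\bibitem{BSB} V.~Barizien, P.~Sekatski and J.-D. Bancal. Custom Bell inequalities from formal sums of squares. \emph{Quantum} 8, 1333 (2024). arXiv:2308.08601.

\bibitem{BHK} A.~Bene Watts, J.~W. Helton and I.~Klep. Noncommutative Nullstellens\"atze and perfect games. \emph{Ann. Henri Poincar\'e} 24 (2023).

\bibitem{CHSH} J.~F. Clauser, M.~A. Horne, A.~Shimony and R.~A. Holt. Proposed experiment to test local hidden-variable theories. \emph{Phys. Rev. Lett.} 23, 880 (1969).

\bibitem{Col} A.~Coladangelo. A generalization of the CHSH inequality self-testing maximally entangled states of any local dimension. arXiv:1803.05904 (2018).

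\bibitem{CGS} A.~Coladangelo, K.~T. Goh and V.~Scarani. All pure bipartite entangled states can be self-tested. \emph{Nat. Commun.} 8, 15485 (2017).

\bibitem{CS} A.~Coladangelo and J.~Stark. An inherently infinite-dimensional quantum correlation. \emph{Nat. Commun.} 11, 3335 (2020).

\bibitem{CMMN}D.~Cui, A.~Mehta, H.~Mousavi and S.~S. Nezhadi. A generalization of CHSH and the algebraic structure of optimal strategies. \emph{Quantum} 4, 346 (2020). arXiv:1911.01593.

\bibitem{Fri} T.~Fritz. Tsirelson's problem and Kirchberg's conjecture. \emph{Rev. Math. Phys.} 24, 1250012 (2012).

\bibitem{Gol} G.~H. Golub. Some modified matrix eigenvalue problems. \emph{SIAM Rev.} 15, 318--334 (1973).

\bibitem{JNVWY} Z.~Ji, A.~Natarajan, T.~Vidick, J.~Wright and H.~Yuen. $\mathrm{MIP}^*=\mathrm{RE}$. arXiv:2001.04383 (2020).

\bibitem{KLM} I.~Klep, N.~Leijenhorst and V.~Magron. Robust self-testing with CHSH mod 3. arXiv preprint (April 2026).

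\bibitem{MPS} L.~Man\v{c}inska, J.~Prakash and C.~Schafhauser. Constant-sized robust self-tests for states and measurements of unbounded dimension. \emph{Commun. Math. Phys.} 405 (2024).

\bibitem{MY} D.~Mayers and A.~Yao. Self testing quantum apparatus. \emph{Quantum Inf. Comput.} 4, 273--286 (2004).

\bibitem{NW} A.~Natarajan and J.~Wright. $\mathrm{NEEXP}\subseteq\mathrm{MIP}^*$. In \emph{Proc. 60th IEEE Symposium on Foundations of Computer Science} (2019).

\bibitem{NZ} A.~Natarajan and T.~Zhang. Quantum free games. In \emph{Proc. 55th ACM Symposium on Theory of Computing} (2023).

\bibitem{PSA} P.~Pandya, S.~Sarkar and R.~Augusiak. Classifying the simplest Bell inequalities beyond qubits and their applications towards self-testing. arXiv:2602.08469 (2026).

\bibitem{SATWAP} A.~Salavrakos, R.~Augusiak, J.~Tura, P.~Wittek, A.~Ac\'in and S.~Pironio. Bell inequalities tailored to maximally entangled states. \emph{Phys. Rev. Lett.} 119, 040402 (2017).

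\bibitem{Sar} S.~Sarkar. Certification of entangled quantum states and quantum measurements in Hilbert spaces of arbitrary dimension. arXiv:2302.01325 (2023).

\bibitem{SBJ} S.~Sarkar, J.~J. Borka\l a, C.~Jebarathinam, O.~Makuta, D.~Saha and R.~Augusiak. Self-testing of any pure entangled state with the minimal number of measurements and optimal randomness certification in a one-sided device-independent scenario. \emph{Phys. Rev. Applied} 19, 034038 (2023).

\bibitem{SSKA} S.~Sarkar, D.~Saha, J.~Kaniewski and R.~Augusiak. Self-testing quantum systems of arbitrary local dimension with minimal number of measurements. \emph{npj Quantum Inf.} 7, 151 (2021).

\bibitem{Slo} W.~Slofstra. The set of quantum correlations is not closed. \emph{Forum Math. Pi} 7, e1 (2019).

\bibitem{SB} I.~\v{S}upi\'c and J.~Bowles. Self-testing of quantum systems: a review. \emph{Quantum} 4, 337 (2020).

\bibitem{YN} T.~H. Yang and M.~Navascu\'es. Robust self-testing of unknown quantum systems into any entangled two-qubit states. \emph{Phys. Rev. A} 87, 050102(R) (2013).

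\end{thebibliography}

\end{document}
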